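\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[Non-algebraic Anosov Actions of Higher Rank]{Anosov Actions of Higher Rank\\ that are not Algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37C85; Secondary 37D20, 37D30, 22E40}

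\begin{abstract}
We construct a real-analytic Anosov action of $\SL_6(\R)\times\SL_3(\R)\times\SL_3(\R)$ on a closed manifold that has no invariant probability measure. Thus Anosov actions of higher rank semisimple groups need not be algebraic. The restriction to the diagonal subgroup is not orbit equivalent, on any finite cover, to an algebraic action or to an action with a rank one factor. Thus the Katok--Spatzier conjecture for Anosov actions of $\R^k$ fails even up to orbit equivalence. A variant of the construction has a dense orbit.
\end{abstract}

\maketitle

\section*{Introduction}

Anosov flows can be perturbed, cut and glued. Hyperbolic actions of larger groups are expected to allow nothing of the kind. The expectation has an abelian form, due to Katok and Spatzier, and a semisimple form, which belongs to the Zimmer program; see \cite{Gor,SV,DSVX}.

\medskip
{\bf Global Rigidity Conjecture}: Up to finite covers and smooth conjugacy, the following actions on closed manifolds are algebraic:
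\begin{itemize}
\item[(a)] Anosov actions of $\R^k$, $k\ge2$, without rank one factors;
\item[(b)] Anosov actions of semisimple Lie groups whose simple factors all have real rank at least two.
\end{itemize}
\medskip

Much is known in its favor. Rodriguez Hertz and Wang \cite{RHW} proved the $\Z^k$ version of (a) on infranilmanifolds. Spatzier and Vinhage \cite{SV} proved (a) for cone transitive, totally Cartan actions. After work of Goetze and Spatzier \cite{GS}, statement (b) was proved by Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} for volume preserving actions with a dense set of Anosov elements.

In the other direction, Vinhage \cite{Vin} found counterexamples to (a). They are time changes of products of two Anosov flows, so the rank one factors are lost only through the parametrization of the orbits. Since then (a) is often stated for actions with a dense set of Anosov elements \cite{Spa}. This leaves open whether the conjecture correctly describes the orbit structure of a general Anosov action.

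\medskip
{\bf Basic Question:} Is every Anosov action of $\R^k$ orbit equivalent, on a finite cover, either to an algebraic action or to an action with a rank one factor? Does (b) hold without further hypotheses?
\medskip

We answer both questions in the negative. Our examples have no invariant volume and their Anosov elements are not dense. The versions of the conjecture that assume either property are not settled here.

One step of our argument resembles a device used by Roldan \cite{Rol}, following Saghin. The constant forms of a linear model on a torus are closed and non-degenerate along its invariant bundles. If a more complicated system still carries such a form, then topology dictates the growth along the bundle. Our forms take values in a flat bundle. We split the linear model as $N\oplus V$. The constant forms dual to $V$ are kept, and they give hyperbolicity along $V$. The summand $N$ is identified with the unipotent radical of a parabolic subgroup $P\subset\SL_n(\R)$, and we add the Grassmannian $P\backslash\SL_n(\R)$ as a base. The dynamics on this base is gradient-like. Each unstable direction that it loses from one fixed point to the next is regained in $N$.

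The ingredients have precedents. Inducing actions from parabolic subgroups is a standard source of actions without invariant measure \cite{Stu,NZ}. For $\SL_2(\R)$ it gives the leafwise geodesic flow of a locally free action of the affine group; see \cite{MMV}. Our fibers are variants of the twisted Weyl chamber flows of \cite{KS}. An exchange of a hyperbolic direction between base and fiber occurs in \cite{HHU}, and the first Anosov flows with a proper attractor are those of \cite{FW}. What appears to be new is that an induced action can be Anosov and have no trace of rank one.

\section{Presentation of Results}

\subsection{Precise Setting}
Manifolds are closed and connected, and so are their finite covers.

\begin{defn}
Let $\alpha$ be a locally free $C^1$ action of $\R^k$ on $M$. An element $a$ is \emph{Anosov} if there is a continuous invariant splitting $TM=E^s\oplus E^0\oplus E^u$, with $E^0$ tangent to the orbits, such that $\alpha(a)$ uniformly contracts $E^s$ and uniformly expands $E^u$. The action is \emph{Anosov} if it has an Anosov element, and \emph{totally Anosov} if such elements are dense. An action of a product of groups $\SL_m(\R)$ is Anosov if its restriction to the positive diagonal subgroup is Anosov.
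\end{defn}

An \emph{algebraic} action is an action by translations on a double coset space $C\backslash\mathbf L/\Lambda$, where $\Lambda$ is a cocompact lattice in a Lie group $\mathbf L$ and $C$ is a compact subgroup commuting with the action. We only use that such an action preserves a smooth volume.

\begin{defn}
A \emph{rank one factor} of an action $\beta$ of $\R^k$ on $M$ consists of a continuous flow $\psi$ on a compact metric space $X$ with more than one point, a continuous surjection $\pi\colon M\to X$, and a nonzero linear form $\sigma$ on $\R^k$, such that $\pi\circ\beta(a)=\psi_{\sigma(a)}\circ\pi$ for all $a$.
\end{defn}

This notion is deliberately broad: $X$ need not be a manifold and $\psi$ may have fixed points. It includes the smooth rank one factors of \cite{SV,Vin}. Two locally free $C^1$ actions of $\R^k$ are \emph{orbit equivalent} if a homeomorphism carries the orbits of one onto those of the other. If they act on the same manifold with the same orbits, each is a \emph{$C^1$ time change} of the other.

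\subsection{Statement of Results}

\begin{thma}
The group $\SL_6(\R)\times\SL_3(\R)\times\SL_3(\R)$ has a real-analytic action on a manifold of dimension $60$ with the following properties.
\begin{enumerate}
\item It is locally free, minimal and Anosov, with analytic stable and unstable bundles.
\item It preserves no probability measure. In particular, no lift to a finite cover is topologically conjugate to an algebraic action.
\item No such lift is $C^1$ conjugate to an action by translations on a space $\mathbf L/\Lambda$, even if $\Lambda$ is an arbitrary closed subgroup of the Lie group $\mathbf L$.
\end{enumerate}
\end{thma}

Restricting to the diagonal subgroup answers the first half of the question.

\begin{thmb}
Let $\alpha$ be the Anosov action of $\R^9$ given by Theorem A. Let $\beta$ be orbit equivalent to the lift of $\alpha$ to a finite cover. Then:
\begin{enumerate}
\item $\beta$ has no rank one factor.
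\item $\beta$ preserves no probability measure of full support, so it is not algebraic.
\item If $\beta$ is a $C^1$ time change of the lift, then $\beta$ is not totally Anosov.
\end{enumerate}
\end{thmb}

Statement (a) is sometimes formulated for transitive actions only. The next example has a dense orbit.

\begin{thmc}
There is a real-analytic Anosov action $\alpha$ of $\R^9$ on a manifold of dimension $42$ with the following properties.
\begin{enumerate}
\item It has a dense orbit.
\item No lift of $\alpha$ to a finite cover has a rank one factor.
\item If $\beta$ is orbit equivalent to such a lift, then every rank one factor of $\beta$ is a single periodic orbit, and items {\rm(2)} and {\rm(3)} of Theorem B hold.
\end{enumerate}
\end{thmc}

Factors consisting of one periodic orbit carry no hyperbolicity. Every suspension of a $\Z^k$ action has them.

\section{Definitions and Notations}

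\subsection{Time changes}
Let $\beta$ be orbit equivalent to $\alpha$. After transporting $\beta$ by the homeomorphism, we may assume that the two actions have the same orbits. The two orbit maps of a point $x$ are universal coverings of the same leaf. So there is a unique homeomorphism $\tau(\cdot,x)$ of $\R^k$, fixing $0$, such that
\[\alpha(a)x=\beta(\tau(a,x))x .\]
Write $\tau'(\cdot,x)$ for its inverse. Then $\tau$ and $\tau'$ are continuous cocycles over $\alpha$ and $\beta$ respectively. They are $C^1$ for a $C^1$ time change.

If $O$ is a compact orbit and $x\in O$, then $\tau(\cdot,x)$ restricts to an isomorphism between the two stabilizers, which are lattices. Let $\tau_O\in\GL_k(\R)$ be its linear extension. By periodicity,
\begin{equation}\label{e:lin}
\tau'(b,x)=\tau_O^{-1}b+O(1)\qquad\text{uniformly in }b\in\R^k,\ x\in O .
\end{equation}

Given a rank one factor of $\beta$, put $c=\sigma\circ\tau$. Then for every $x$
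\begin{equation}\label{e:c}
\pi(\alpha(a)x)=\psi_{c(a,x)}\pi(x),\qquad c(\R^k,x)=\R .
\end{equation}
By the cocycle identity, $c(a+a',x)-c(a,x)$ is bounded when $a'$ is bounded.

\subsection{Some tools}\label{s:tools}
Let $F=\Q(\sqrt2)$ and $E=F(\cos\frac{2\pi}7)$, a totally real field of degree six. Let $D=E\oplus Ej\oplus Ej^2$ be the cyclic algebra over $F$ in which $j^3=2$ and $j$ induces a generator of the Galois group of $E/F$. The corresponding algebra over $\Q$ is a division algebra, because $2$ is inert in $\Q(\cos\frac{2\pi}7)$. Since $[F:\Q]$ is prime to $3$, so is $D$. Fix an isomorphism
\[U:=D\otimes_\Q\R\cong M_3(\R)\oplus M_3(\R)\]
under which $E$ is diagonal. Let $\OO=\OO_E\oplus\OO_Ej\oplus\OO_Ej^2$, where $\OO_E$ is the ring of integers of $E$. It is a lattice in $U$. Let $\Delta\subset\OO$ be the group of elements of reduced norm one.

We use the following standard facts; see \cite{Mor} for (F1) and (F4).
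\begin{itemize}
\item[(F1)] $\Delta$ is an irreducible cocompact lattice in $\SL_3(\R)^2$. It is Zariski dense and has property (T).
\item[(F2)] By Zariski density, $\Delta$ spans $D$ over $\Q$. Hence $D$ is an irreducible $\Q[\Delta]$-module under left multiplication.
\item[(F3)] Let $h\neq0$ be a diagonal element of the Lie algebra of $\SL_3(\R)^2$. The group generated by the root groups that are negative on $h$ acts minimally on $\Delta\backslash\SL_3(\R)^2$. Indeed $\exp h$ is mixing by Moore's theorem, so its horospherical subgroup is uniquely ergodic \cite{Bow,EP}.
\item[(F4)] (Mautner's lemma.) In a unitary representation, a vector fixed by $g$ is fixed by every $u$ such that $g^mug^{-m}\to1$ as $m\to\infty$.
\end{itemize}

\section{Examples}

\subsection{The general construction}
Let $G=\SL_n(\R)$ and $1\le p<n$. For a subset $I\subset\{1,\dots,n\}$ with $p$ elements, let $e_I\in\bigwedge^p\R^n$ be the corresponding basis vector, and put $e=e_{\{1,\dots,p\}}$. Let $P$ be the stabilizer of the ray $\R_+e$. It is connected, with unipotent radical $N=M_{p\times(n-p)}(\R)$. Define $\chi\colon P\to\R$ by $qe=\exp(\chi(q))\,e$.

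Let $H$ be a product of groups $\SL_m(\R)$ and copies of $\R$. Let $\fa_G$ and $\fa_H$ be the diagonal subalgebras, where $\fa_H$ includes the abelian factors. Put $\R^k=\fa_G\oplus\fa_H$. For $a\in\R^k$, write $a_G,a_H$ for its components, $a_1,\dots,a_n$ for the entries of $a_G$, and $a_I=\sum_{i\in I}a_i$.

Let $\rho\colon P\times H\to\GL(V)$ be a real representation that is trivial on $N$, and put $S=V\rtimes(P\times H)$. We assume:
\begin{itemize}
\item[(H1)] $S$ has a cocompact lattice $\Gamma$;
\item[(H2)] $V$ is a sum of real weight spaces $V_\mu$ of $\fa_H$, and no weight $\mu$ is zero.
\end{itemize}
The group $S$ acts freely and properly on $G\times H\times V$ by
\[(q,h_0,v_0)\cdot(g,h,v)=\big(qg,\ h_0h,\ v_0+\rho(q,h_0)v\big),\]
with quotient $P\backslash G$. Therefore
\[M=\Gamma\backslash(G\times H\times V)\]
is a closed analytic manifold. An element $(g_1,h_1)\in G\times H$ acts on it by $(g,h,v)\mapsto(gg_1^{-1},hh_1^{-1},v)$. This action is locally free. We write $\alpha(a)$ for the action of $\exp a$.

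Let $\Gr$ be the oriented Grassmannian, viewed in the unit sphere of $\bigwedge^p\R^n$. The map
\[\varpi\colon M\to\Gr,\qquad\varpi(g,h,v)=g^{-1}e/|g^{-1}e|,\]
is a $G$-equivariant and $H$-invariant fiber bundle with fiber $Y=\Gamma\backslash S$. We let $s\in S$ act on $Y$ by $y\mapsto ys^{-1}$.

The points $\pm e_I$ are called \emph{vertices}. Each vertex equals $w^{-1}e$ for a signed permutation matrix $w\in\SO(n)$, and $s\mapsto s\cdot(w,1,0)$ identifies $Y$ with the fiber over it. Under this identification $\alpha(a)$ is the action of $\exp(wa_Gw^{-1}+a_H)\in S$. When working over a vertex we regard $\R^k$ as a subalgebra of the Lie algebra of $S$ in this way.

\begin{prop}\label{p:anosov}
The action $\alpha$ is Anosov, with analytic stable and unstable bundles.
\end{prop}

\begin{proof}
The $V$-valued form $dv$ descends to a closed $1$-form on $M$ with values in the flat bundle of monodromy $\rho|_\Gamma$. It is invariant under $G\times H$, it vanishes on the orbits of this group, and it is non-degenerate on the complementary invariant bundle $\V$ tangent to the factor $V$. So to measure growth on $\V$ we only need a norm on the flat bundle.

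Each $V_\mu$ is invariant under $\rho(P)$. Choose an inner product on $V$ that is invariant under $\rho(P\cap\SO(n))$ and makes the $V_\mu$ orthogonal. At $(g,h,v)$ write $g=q\kappa$ with $q\in P$ and $\kappa\in\SO(n)$. Give a vector $\xi\in\V$ the coordinate
\[\bar\xi=\rho(q,h)^{-1}dv(\xi).\]
It is well defined and $S$-invariant up to the action of $P\cap\SO(n)$. Hence the norm $\|\xi\|=|\bar\xi|$ and the analytic subbundles $\V_\mu=\{\bar\xi\in V_\mu\}$ are defined on $M$.

Write $\kappa\exp(-a_G)=q_1\kappa_1$ in the same way. Then $q_1$ lies in a compact set depending only on $a_G$. Since $D\alpha(a)$ preserves $dv(\xi)$, it replaces $\bar\xi$ by $\rho(q_1^{-1},\exp a_H)\bar\xi$. So $\V_\mu$ is invariant, and on it
\[C(a_G)^{-1}e^{\mu(a_H)}\|\xi\|\le\|D\alpha(a)\xi\|\le C(a_G)\,e^{\mu(a_H)}\|\xi\| .\]

The tangent bundle of the $G\times H$-orbits is the sum of $E^0$ and one line bundle for each root $\lambda$ of $G\times H$. That line is spanned by a vector field which $\alpha(a)$ multiplies by $e^{\lambda(a)}$. Fix a regular $a_G$, and choose $a_H$ outside the kernels of all roots of $H$ and all weights $\mu$. After multiplying $a_H$ by a large number, each root line and each $\V_\mu$ is uniformly contracted or uniformly expanded.
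\end{proof}

\begin{prop}\label{p:measure}
Every $\alpha$-invariant probability measure on a finite cover of $M$ is carried by the fibers over the vertices. No action orbit equivalent to a lift of $\alpha$ preserves a probability measure of full support.
\end{prop}

\begin{proof}
If the numbers $a_I$ are distinct, every forward orbit of $\exp a_G$ in $\Gr$ converges to a vertex. The first claim follows from Poincar\'e recurrence. In a flow box, an invariant measure of a locally free $\R^k$ action is the product of Lebesgue measure with a holonomy invariant transverse measure, and conversely. So an orbit equivalence matches the supports of the invariant measures of the two actions.
\end{proof}

\subsection{A six-dimensional model}
Take a totally real cubic field. Its integers form a lattice in $\R^3$. Its totally positive units form a lattice in $T=\{t_1+t_2+t_3=0\}$, which scales the $i$-th axis by $e^{t_i}$. This gives a cocompact lattice in $S=\R^3\rtimes T$. Take $n=2$, let $N$ be the first axis and $V$ the span of the other two, and put $P=N\rtimes\R(2,-1,-1)$ and $H=\{t_1=0\}$. We get an Anosov action of $\R^2$ on a $6$-manifold.

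Here $\Gr$ is a circle. Over a sink the circle is contracted and $N$ is expanded, and over a source the roles are reversed. The flow on the circle is a rank one factor in our sense, which is why we pass to larger groups.

\subsection{Example I}
Let $L=\SL_3(\R)^4$ and $T=\R$ act on the space $U$ of Section~\ref{s:tools} by
\[(g_1,g_2,g_3,g_4,t)\cdot(X_1,X_2)=\big(e^{t}g_1X_1g_2^{-1},\ e^{-t}g_3X_2g_4^{-1}\big),\]
and put $S=U\rtimes(L\times T)$. Let $\Gamma_L=\Delta\times\Delta$, where the first copy occupies the coordinates $(g_1,g_3)$ and the second $(g_2,g_4)$. It acts on $U$ by left and right multiplication. Let $\Lambda=\Z\log(3+2\sqrt2)\subset T$, which acts by multiplication by units of $F$. Both groups preserve $\OO$, so
\[\Gamma=\OO\rtimes(\Gamma_L\times\Lambda)\]
is a cocompact lattice in $S$.

Take $n=6$ and $p=3$. Let $N$ and $V$ be the first and second summands of $U$. Sending $(g_1,g_2,t)$ to $\diag(e^{t/2}g_1,e^{-t/2}g_2)$ identifies $N\rtimes\{(g_1,g_2,t)\}$ with $P$, and $t=\frac23\chi$. With $H=\{(g_3,g_4)\}$ we have $S=V\rtimes(P\times H)$, and (H2) holds. Here $k=5+4=9$ and $\dim M=35+16+9=60$. Each $\V_\mu$ is a line bundle. Over the vertices $\pm e_I$ its Lyapunov exponent is
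\begin{equation}\label{e:expI}
\mu(a_H)-\tfrac23a_I .
\end{equation}

\subsection{Example II}
Let $L=\SL_3(\R)^2$ act on $U$ by left multiplication, and let $\Gamma_L=\Delta$. Let $T=\{t\in\R^6:\sum t_i=0\}$ act by multiplying the $i$-th of the six columns by $e^{t_i}$. By Dirichlet's theorem, right multiplication by the totally positive units of $\OO_E$ gives a lattice $\Lambda_0\subset T$. Put $\Lambda=2\Lambda_0$. Again $\Gamma=\OO\rtimes(\Gamma_L\times\Lambda)$ is a cocompact lattice in $S=U\rtimes(L\times T)$.

Take $n=4$ and $p=3$. Let $N$ be the first column and $V$ the sum of the other five. Choose $t^0\in T$ with $t^0_1=\frac43$ that lies in no hyperplane of $T$ rational with respect to $\Lambda$. Sending $(g_1,st^0)$ to $\diag(e^{s/3}g_1,e^{-s})$ identifies $N\rtimes(\SL_3(\R)\times\R t^0)$ with $P$, and $\chi(t^0)=1$. Let $H$ be the product of the second factor of $L$ with $T_1=\{t_1=0\}$. Then $S=V\rtimes(P\times H)$, and (H2) holds because $t_2,\dots,t_6$ are nonzero on $T_1$. Here $k=3+2+4=9$ and $\dim M=15+12+15=42$.

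The second column is a weight space of $\fa_H$. Over $\pm e_I$, the corresponding bundle $\V_\mu$ has the three exponents
\begin{equation}\label{e:expII}
a_i+(t^0_2-\tfrac13)\,a_I+t_2(a_H),\qquad i\in I .
\end{equation}

\subsection{Common features}\label{s:common}
In both examples $Y$ is a bundle with fiber the torus $U/\OO$ over $(\Gamma_L\backslash L)\times(\Lambda\backslash T)$. By (F2), every nonzero $L$-invariant subspace of $U$ has dense image in this torus. In Example I we also write $t^0$ for the element of $T$ with $\chi(t^0)=1$.

The units of $\OO_E$ of relative norm one over $F$ have rank four. So they contain a lattice of the positive diagonal group of $\SL_3(\R)^2$. Consequently, over each vertex, the $\alpha$-orbit of the identity coset of $Y$ is compact.

Finally, $\Gr$ is simply connected in both examples. So in a finite cover of $M$ the preimage of every fiber of $\varpi$ is connected.

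\section{Proof of Theorem A}

We use the action of $G\times H$ in Example I. Proposition~\ref{p:anosov} gives (1), except for minimality. A nonempty closed invariant set meets the fiber over $e$ in a nonempty closed subset of $Y$ invariant under $P\times H=N\rtimes(L\times T)$. The group $L\times T$ is transitive on the base of $Y$, and the orbits of $N$ are dense in the torus fibers. So this subset is $Y$, and the invariant set is $M$.

By Proposition~\ref{p:measure}, an invariant probability measure would project to a $G$-invariant measure on $\Gr$ with finite support. There is none, which proves (2).

For (3), take $a\in\fa_G$ with integer entries and $a_I=1$ for some $I$. It has integer eigenvalues in every finite-dimensional representation of $\mathfrak{sl}_6(\R)$. For an action by translations on $\mathbf L/\Lambda$, the derivative cocycle of $\exp a$ is a quotient of the constant cocycle $\exp(\operatorname{ad}a)$ on the Lie algebra of $\mathbf L$. Its Lyapunov exponents, for any invariant measure, are therefore integers. But by \eqref{e:expI}, the invariant measure on a compact orbit over $e_I$ has the exponent $-\frac23$. \qed

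\section{Proof of Theorem B}

Until the last step, $M$ is either Example I or Example II. We fix a finite cover $\hat M$ and keep the names $\alpha$ and $\varpi$ for the lifts. We first show that a rank one factor collapses the fibers over the vertices to closed orbits. We then extend this to all of $\hat M$, and use closed $1$-forms to exclude the remaining circle.

By a \emph{weight} we mean a root of $G$ or a nonzero weight of $\R^k$ on the Lie algebra of $S$.

\begin{lem}\label{l:min}
Let $\hat Y\subset\hat M$ be the fiber over a vertex. Let $h\in\R^k$ be such that any two weights vanishing on $h$ are proportional. Let $W_h\subset S$ be the unipotent group whose Lie algebra is the sum of the weight spaces negative on $h$. Then $\exp(\R^k)W_h$ acts minimally on $\hat Y$.
\end{lem}

\begin{proof}
Consider first a nonempty closed invariant set $C\subset Y$. The element $h$ has a nonzero component in each copy of $\SL_3(\R)^2$ that carries a copy of $\Delta$. By (F3), and since $T\subset\exp(\R^k)$, the set $C$ projects onto $(\Gamma_L\backslash L)\times(\Lambda\backslash T)$.

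The weights of $U$ add up to zero and are not all proportional. So $W_h$ contains a line $\R u\subset U$. Over the point represented by $g\in L\times T$, this line acts on $U/\OO$ by translations in the direction $gu$. Let $\ell\ne0$ be a rational linear form on $U$. By (F2), the analytic function $g\mapsto\ell(gu)$ is not identically zero. Hence $\R gu$ is dense in the torus for a residual set of $g$. Thus $C$ contains a dense set of fibers, and $C=Y$.

The group is simply connected, so its action lifts to $\hat Y$. Let $\hat C\subset\hat Y$ be closed and invariant. The number of points of $\hat C$ above $y\in Y$ is an invariant, upper semicontinuous function of $y$. By minimality it is constant. So $\hat C$ is also open, and $\hat Y$ is connected.
\end{proof}

Call $I$ and $J$ \emph{adjacent} if they differ in exactly one index. In that case the \emph{edge} between two vertices $\pm e_I$ and $\pm e_J$ is the closed quarter circle joining them, which lies in $\Gr$.

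In the next two statements, $(X,\psi,\pi,\sigma)$ is a rank one factor of an action $\beta$ orbit equivalent to $\alpha$ on $\hat M$.

\begin{lem}\label{l:edge}
Let $\hat Y$ be the fiber over a vertex $\pm e_I$. Then $\gamma=\pi(\hat Y)$ is a periodic orbit or a fixed point of $\psi$. For all $J$ adjacent to $I$, with at most one exception, $\pi$ maps the preimages of the edges from this vertex to $e_J$ and $-e_J$ into $\gamma$.
\end{lem}

\begin{proof}
Let $O\subset\hat Y$ be a compact orbit and put $\gamma=\pi(O)$. It is a compact orbit of $\psi$. Choose $h$ in the kernel of $\sigma_O=\sigma\circ\tau_O$ so that the only weights vanishing on $h$ are multiples of $\sigma_O$.

To each adjacent $J$ there corresponds a root $\lambda_J$ of $G$ whose root group $U_J$ moves $e_I$ along $e_I+\R e_J$. These roots are pairwise non-proportional, so at most one of them vanishes on $h$. Fix any other $J$. Replacing $h$ by $-h$ if necessary, assume $\lambda_J(h)<0$.

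We claim that $\pi(U_JW_hO)\subset\gamma$. Let $b=m\tau_Oh$, with $m$ large, so that $\sigma(b)=0$. By \eqref{e:lin} and continuity, $O$ has a neighborhood in $\hat M$ on which $\lambda(\tau'(b,\cdot))<-1$ for every weight $\lambda$ with $\lambda(h)<0$. For $y=u\cdot(s\cdot x)$ with $u\in U_J$, $s\in W_h$ and $x\in O$, we have
\begin{equation}\label{e:conj}
\alpha(a)y=(e^aue^{-a})\cdot\big((e^ase^{-a})\cdot\alpha(a)x\big).
\end{equation}
Suppose that $u$ and $s$ are close to the identity, and apply this with $a=\tau'(b,y)$. Then $\beta(b)y$ has the same form, with $\log u$ and $\log s$ shrunk by a factor at least $e$. By induction, the iterates $\beta(b)^jy$ approach $O$. Since $\pi\circ\beta(b)=\pi$ and $\gamma$ is closed, $\pi(y)\in\gamma$.

For general $u$ and $s$, first apply \eqref{e:conj} with $a$ a large multiple of $h$, and use that $\pi^{-1}(\gamma)$ is $\alpha$-invariant. The claim follows.

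By Lemma~\ref{l:min}, $W_hO$ is dense in $\hat Y$. So $\pi$ maps the closure of $U_J\hat Y$ into $\gamma$. This closure is the preimage of the two edges in question, and it contains $\hat Y$.
\end{proof}

\begin{prop}\label{p:circle}
$X$ is a single periodic orbit of $\psi$.
\end{prop}

\begin{proof}
Let $X_0$ be the union of the finitely many compact orbits given by Lemma~\ref{l:edge}. Let $x\in\hat M$ be such that all the coordinates of $\varpi(x)$ are nonzero, and let $\epsilon_I$ be their signs. We show that $\pi(x)\in X_0$. Such points are dense and $X$ is connected, so this suffices.

Suppose that $\pi(x)\notin X_0$. Call an adjacent pair $\{I,J\}$ \emph{good} if $\pi$ maps the preimage of the edge from $\epsilon_Ie_I$ to $\epsilon_Je_J$ into $X_0$. By Lemma~\ref{l:edge}, each $I$ belongs to at most one pair that is not good. Since $n\ge3$, every adjacent pair lies in a triangle of adjacent pairs. Hence the graph of good pairs is connected and contains every $I$.

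The compact set $\varpi(\pi^{-1}(\pi(x)))$ is disjoint from the good edges. For $R>0$ define convex subsets of $\R^k$ by
\begin{align*}
\Omega_I&=\{a:\ a_I\ge a_{I'}+R\ \text{ for all }I'\ne I\},\\
\Omega_{IJ}&=\{a:\ a_I\ge a_{I'}+R\ \text{ for all }I'\ne I,J\}.
\end{align*}
We have $\emptyset\neq\Omega_I\subset\Omega_{IJ}$. For adjacent $I$ and $J$, the sets $\Omega_{IJ}$ and $\Omega_{JI}$ meet. Indeed, up to a common constant, take $a_i=R$ on $I\cap J$, $a_i=-R$ outside $I\cup J$, and $a_i=0$ at the two remaining indices. So the union $\Omega$ of the sets $\Omega_{IJ}\cup\Omega_{JI}$ over good pairs is connected.

The element $a$ multiplies the $I$-th coordinate of $\varpi(x)$ by $e^{a_I}$, before normalization. So if $R$ is large and $a\in\Omega$, the point $\varpi(\alpha(a)x)$ is so close to a good edge that $\pi(\alpha(a)x)\ne\pi(x)$. By \eqref{e:c}, $c(\cdot,x)$ does not vanish on $\Omega$, and hence has constant sign there.

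On the other hand, every $a$ is within a bounded distance of $\Omega$. To see this, choose $I$ maximizing $a_I$, add $R$ to the entries indexed by $I$, and subtract the mean; the result lies in $\Omega_I$. Therefore $c(\cdot,x)$ is bounded above or bounded below on $\R^k$. This contradicts \eqref{e:c}.
\end{proof}

\begin{lem}\label{l:forms}
If $X$ is a periodic orbit, there is a linear form $\ell$ on $T$, proportional to a form that is rational with respect to $\Lambda$, such that
\begin{equation}\label{e:bus}
c(a,x)=-\ell(t^0)\log\big|\exp(a_G)\varpi(x)\big|-\ell(a_H)+O(1).
\end{equation}
Here $\ell$ is extended to $S$, and to its Lie algebra, by zero on $U$ and $L$.
\end{lem}

\begin{proof}
For any linear form $\ell$ on $T$, the function
\[\varphi_\ell(g,h,v)=\ell(h)-\ell(t^0)\log|g^{-1}e|\]
satisfies $\varphi_\ell(s\cdot z)=\ell(s)+\varphi_\ell(z)$ for $s\in S$. So $d\varphi_\ell$ is a closed $1$-form on $M$. Its integral along the orbit from $x$ to $\alpha(a)x$ is the main term of \eqref{e:bus}.

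These forms represent all of $H^1(\hat M;\R)$. Indeed $\pi_1(\hat M)$ maps with finite kernel onto a subgroup $\Gamma'\subset\Gamma$ of finite index. A homomorphism $\Gamma'\to\R$ vanishes on $\Gamma'\cap\Gamma_L$ by property (T). It vanishes on $\Gamma'\cap\OO$, because no nonzero linear form on $U$ is invariant under $\Gamma'\cap\Lambda$. So it is the restriction of some $\ell$.

Identify $X$ with $\R/r\Z$ so that $\psi$ has unit speed, and choose $\ell$ representing the class of $\pi$. Then $\ell(\Gamma'\cap\Lambda)\subset r\Z$. On the universal cover, a lift of $\pi$ differs from $\varphi_\ell$ by a bounded function. By \eqref{e:c} and continuity in $a$, the increment of this lift from $x$ to $\alpha(a)x$ is $c(a,x)$.
\end{proof}

\begin{prop}\label{p:total}
No $C^1$ time change $\beta$ of $\alpha$ on $\hat M$ is totally Anosov.
\end{prop}

\begin{proof}
On the normal bundle $T\hat M/E^0$, the derivative of $\beta(b)$ at $x$ equals that of $\alpha(a)$ with $a=\tau'(b,x)$. So the root lines and the bundles $\V_\mu$ give a continuous $\beta$-invariant splitting of the normal bundle. If $b$ is Anosov, its stable and unstable bundles split accordingly. By connectedness, each summand then has the same number of positive exponents on all compact orbits.

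Suppose that Anosov elements are dense. Take compact orbits $O$ and $O'$ over $e_I$ and $e_J$, and put $B=\tau_{O'}^{-1}\tau_O$. By \eqref{e:lin}, for a dense set of $a$, each summand has as many exponents over $e_I$ positive at $a$ as it has exponents over $e_J$ positive at $Ba$.

If the exponents of a summand are pairwise non-proportional, the jumps of this counting function determine them up to positive factors. So composition with $B$ carries the exponents over $e_J$ bijectively to positive multiples of those over $e_I$. In particular, it carries each root to a positive multiple of itself. Using the relations $(a_i-a_j)+(a_j-a_l)=a_i-a_l$, we see that it multiplies all the roots of $G$ by the same number $\delta>0$.

In Example I, composition with $B$ also preserves $\fa_H^*$, which is spanned by roots. Take $J$ complementary to $I$, so that $a_J=-a_I$. Comparing the $\fa_G^*$ components of \eqref{e:expI}, we find that $-\delta a_I$ is a positive multiple of $a_I$. This is absurd.

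In Example II take any $J\ne I$. Let $\nu_i$ $(i\in I)$ and $\nu'_j$ $(j\in J)$ be the exponents \eqref{e:expII} over the two vertices. Then $\nu'_j\circ B=c_j\nu_{i(j)}$ with $c_j>0$, so
\[\delta(a_j-a_l)=c_j\nu_{i(j)}-c_l\nu_{i(l)}\qquad(j,l\in J).\]
The term $t_2(a_H)$ forces $c_j=c_l$. So every root with both indices in $J$ is proportional to a root with both indices in $I$. This contradicts $J\neq I$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Items (2) and (3) are Propositions~\ref{p:measure} and~\ref{p:total}. Suppose that $\beta$ has a rank one factor. By Proposition~\ref{p:circle}, Lemma~\ref{l:forms} applies. In Example I we have $H\subset L$, so $\ell(a_H)=0$. Take $x$ such that all coordinates of $\varpi(x)$ are nonzero. Then
\begin{equation}\label{e:max}
\log\big|\exp(a_G)\varpi(x)\big|=\max_I a_I+O(1),
\end{equation}
and $\max_Ia_I\ge0$ because $\sum_Ia_I=0$. So $c(\cdot,x)$ is bounded on one side, contradicting \eqref{e:c}.
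\end{proof}

\section{Proof of Theorem C}

We use Example II. Here $\Gr$ is the sphere $S^3$, and $\exp\fa_G$ acts transitively on each of its sixteen open orthants. We first find an orbit that is dense over one orthant. We then identify the orthants by a finite group.

\begin{lem}\label{l:erg}
The group $\exp\fa_H$ acts ergodically on $Y$.
\end{lem}

\begin{proof}
By (F4) and (H2), an invariant $L^2$ function is invariant under $V$ and under the second factor of $L$. Since $V$ is dense in $U/\OO$, the function descends to $(\Delta\backslash L)\times(\Lambda\backslash T)$. The second factor of $L$ is ergodic on $\Delta\backslash L$, by irreducibility. The form $t_1$ is the logarithm of a field embedding, so it is injective on $\Lambda\cong\Z^5$ and $t_1(\Lambda)$ is dense in $\R$. Hence $T_1$ is ergodic on $\Lambda\backslash T$, and the function is constant.
\end{proof}

Every fiber of $\varpi$ is isomorphic to $Y$ as an $H$-space. So some $\alpha$-orbit is dense in the preimage of the positive orthant.

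\begin{lem}\label{l:finite}
There is a group $\Phi$ of sixteen analytic diffeomorphisms of $M$ that commutes with $\alpha$, acts freely, and permutes the preimages of the orthants transitively.
\end{lem}

\begin{proof}
Let $r=\diag(1,1,1,-1)$ and $\iota_0(g,h,v)=(rgr,h,-v)$. This map normalizes the action of $S$. It induces the automorphism that is the identity on $L\times T$ and $-1$ on $U$, which preserves $\Gamma$.

Choose $t\in\Lambda_0\setminus\Lambda$. As an element of $S$, it normalizes $\Gamma$ and commutes with $\iota_0$, and its square lies in $\Gamma$. So $\iota=t\circ\iota_0$ induces an involution of $M$. It commutes with $\alpha$ and with the eight diagonal sign matrices in $G$. Let $\Phi$ be the group generated by $\iota$ and these matrices.

We have $\varpi\circ\iota=r\varpi$. So $\Phi$ acts on $S^3$ through the third exterior powers of all sixteen sign matrices $m$. Indexing each $e_I$ by its missing index, the third exterior power of $m$ is $(\det m)m$. Thus every change of signs occurs, and the orthants are permuted transitively.

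Suppose that an element of $\Phi$ fixes the class of $(g,h,v)$. Then
\[s\cdot\iota_0^{\,\varepsilon}(gm,h,v)=(g,h,v)\]
for a sign matrix $m\in G$, some $\varepsilon\in\{0,1\}$, and some $s\in\Gamma t^\varepsilon$. The $H$-component of $s$ is trivial. So its $T$-component lies in $\R t^0\cap\Lambda_0=\{0\}$, which forces $\varepsilon=0$. Its $\Delta$-component is trivial too, since $\Delta$ projects injectively to the second factor of $L$. Hence $s\in U$, and $m$ is conjugate to an element of $N$. Therefore $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The action induced on $M/\Phi$ is analytic and Anosov. By Lemmas~\ref{l:erg} and~\ref{l:finite}, it has a dense orbit. Every finite cover of $M/\Phi$ is covered by a finite cover of $M$, and factors, time changes and invariant measures all lift. So (3) follows from Propositions~\ref{p:measure}, \ref{p:circle} and~\ref{p:total}.

For (2), suppose that a lift of $\alpha$ has a rank one factor. Then $c(a,x)=\sigma(a)$ is linear and nonzero. By Proposition~\ref{p:circle}, \eqref{e:bus} and \eqref{e:max},
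\[\sigma(a)=-\ell(t^0)\max_Ia_I-\ell(a_H)+O(1).\]
The function $\max_Ia_I$ is positively homogeneous and not linear, so $\ell(t^0)=0$. But $\ell$ is proportional to a rational form, and $t^0$ lies in no rational hyperplane. Hence $\ell=0$ and $\sigma=0$, a contradiction.
\end{proof}

\section{Considerations}

{\bf 1.} The term $-\frac23a_I$ in \eqref{e:expI} is unavoidable. A group with a lattice is unimodular, so the volume gained along $N$ must be lost along $V$. This term changes from one vertex to another, and it is what prevents the action from being totally Anosov. The conjecture for totally Anosov actions remains open. Theorems B and C show that this hypothesis restricts the orbit foliation itself, since it cannot always be arranged by a time change.

\medskip
{\bf 2.} In our examples each element that is regular in $\fa_G$ has a proper attractor. In particular, the action of Theorem C is not cone transitive. Does the first half of the Basic Question have a positive answer for cone transitive actions, or for volume preserving ones?

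\medskip
{\bf 3.} Hyperbolicity along $V$ comes from the factor $H$, which acts trivially on the Grassmannian. So the construction does not apply to a simple group. Must an Anosov action of a simple Lie group of higher rank preserve a volume?

\begin{thebibliography}{DSVX}

\bibitem[Bow]{Bow} R. Bowen, \emph{Weak mixing and unique ergodicity on homogeneous spaces}, Israel J. Math. \textbf{23} (1976).

\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[EP]{EP} R. Ellis and W. Perrizo, \emph{Unique ergodicity of flows on homogeneous spaces}, Israel J. Math. \textbf{29} (1978).

\bibitem[FW]{FW} J. Franks and R. Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. 819, Springer, 1980.

\bibitem[Gor]{Gor} A. Gorodnik, \emph{Open problems in dynamics and related fields}, J. Mod. Dyn. \textbf{1} (2007).

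\bibitem[GS]{GS} E. Goetze and R. Spatzier, \emph{Smooth classification of Cartan actions of higher rank semisimple Lie groups and their lattices}, Ann. of Math. \textbf{150} (1999).

\bibitem[HHU]{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A non-dynamically coherent example on $\mathbb T^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016).

\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem[MMV]{MMV} M. Mart\'{\i}nez, S. Matsumoto and A. Verjovsky, \emph{Horocycle flows for laminations by hyperbolic Riemann surfaces and Hedlund's theorem}, J. Mod. Dyn. \textbf{10} (2016).

\bibitem[Mor]{Mor} D. W. Morris, \emph{Introduction to Arithmetic Groups}, Deductive Press, 2015.

\bibitem[NZ]{NZ} A. Nevo and R. Zimmer, \emph{Homogenous projective factors for actions of semi-simple Lie groups}, Invent. Math. \textbf{138} (1999).

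\bibitem[RHW]{RHW} F. Rodriguez Hertz and Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. \textbf{198} (2014).

\bibitem[Rol]{Rol} M. Roldan, \emph{Hyperbolic sets and entropy at the homological level}, arXiv preprint, 2014.

\bibitem[Spa]{Spa} R. Spatzier, \emph{On the work of Zhiren Wang on rigidity in dynamics}, arXiv:2512.24444.

\bibitem[Stu]{Stu} G. Stuck, \emph{Minimal actions of semisimple groups}, Ergodic Theory Dynam. Systems \textbf{16} (1996).

\bibitem[SV]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[Vin]{Vin} K. Vinhage, \emph{Instability for rank one factors of product actions}, arXiv:2203.14480.

\end{thebibliography}

\end{document}
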